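\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{defn}[equation]{Definition}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\NN{\mathbb N}
\newcommand\Cc{\mathcal C}
\newcommand\Ff{\mathcal F}
\newcommand\Ss{\mathcal S}
\newcommand\EE{\langle E\rangle}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator\Aut{Aut}
\newcommand\define[1]{\textbf{#1}}

\title{The time evolution operator of a polynomial oscillator as a convergent sum over complex classical paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a quantum particle on the line in a generic confining polynomial potential of any degree. The anharmonic oscillator and the double well are included. We prove that the series of Feynman diagrams attached to each complex classical path is Borel summable. We then prove that, at fixed small $\hbar$, the kernel of $e^{-itH/\hbar}$ equals an absolutely convergent sum of these Borel sums with integer coefficients. The time $t$ may be large and arbitrarily close to the real axis, and the allowed range of $\hbar$ does not shrink as $t$ becomes real. Each coefficient is a finite signed count of curves in the complex energy plane. This establishes, for these systems, the formula that Picard--Lefschetz theory predicts for the real-time path integral.

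\smallskip
\noindent\emph{Key words:} path integrals, Feynman diagrams, Borel summation, Lefschetz thimbles, exact WKB analysis\\
\emph{MSC2020:} 81S40, 81Q20, 34M60, 40G10
\end{abstract}

\section{Introduction}

Our aim is to prove that Feynman diagrams compute the time evolution of a one-dimensional polynomial oscillator exactly, and not only asymptotically. Let
\[ H=-\frac{\hbar^2}{2}\frac{d^2}{dq^2}+V(q), \]
and let $U(t,q_0,q_1)$ be the kernel of $e^{-itH/\hbar}$. Expanding the path integral around a classical path $\gamma$ from $q_0$ to $q_1$ gives a formal series $U_\gamma$ of diagrams \cite{DWM}. Johnson-Freyd \cite{JF} proved that $U_\gamma$ solves Schr\"odinger's equation, and that the sum over real paths has the right initial value, when $\hbar$ is a formal variable. He also pointed out what goes wrong when $\hbar$ is a number. Each $U_\gamma$ diverges in general, and the sum over $\gamma$, which is infinite for a quartic potential, need not converge.

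Picard--Lefschetz theory suggests a remedy \cite{Witten,TK,FT,KS}. One should allow complex paths, replace each $U_\gamma$ by its Borel sum $\Ss U_\gamma$, and find
\[ U=\sum_\gamma n_\gamma\,\Ss U_\gamma,\qquad n_\gamma\in\mathbb Z. \]
This asserts three things: the Borel sums exist, there are such integers, and the sum converges to $U$. Tanizaki and Koike \cite{TK} classified the complex paths of the double well but left infinitely many $n_\gamma$ undetermined. Some of the integers have since been computed numerically in discretized models \cite{ST}. Feldbrugge \cite{Feld} recently tested the formula for the Rosen--Morse barrier, and stresses that this is evidence and not a proof. To our knowledge the formula has not been proved for any anharmonic polynomial. We prove all three assertions for generic polynomials of every even degree $d\ge4$.

Much more is known at fixed energy. The program of Balian and Bloch \cite{BB} led to exact WKB analysis \cite{Voros,DDP}, and Borel summability and resurgence of WKB solutions are now theorems \cite{Nemes,Nik}. Its relation to thimbles is discussed in \cite{SKMU}. For small-time expansions of heat kernels see \cite{Harge,LLT}. These results do not give the formula above. To pass from energy to time one must integrate over the complex energy plane, and so cross the curves on which WKB sums jump, including the points where turning points collide.

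We use three existing ideas. The first is the description of exact WKB analysis by Wronskians and flips of triangulations \cite{GMN,IN,All}. The second is the exact steepest descent method of Aoki, Kawai and Takei \cite{AKT}, in which a descent path branches when it meets a Stokes curve. The third is the notion of broken line, which we adapt from Gross \cite{Gross}. The main new ingredient is Lemma~\ref{count}, an exponential bound on the total multiplicity of the branches. A naive count gives a factorial bound, which would yield neither Borel summability nor convergence.

Section~\ref{statements} states the theorems and five lemmas, and Section~\ref{lemmas} proves the lemmas. Borel summability is proved in Section~\ref{borelproof} and the sum over paths in Section~\ref{mainproof}.

\section{Definitions and statements of the results}\label{statements}

\subsection{Complex paths and their diagrams}

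Let $V$ be a real polynomial of even degree $d\ge4$ with positive leading coefficient. We call $V$ \define{admissible} if its complex critical points are nondegenerate, and two of them share a critical value only when $V$ is even and they are opposite. A generic $V$ is admissible. So is every quartic with nondegenerate critical points, after a translation; examples are $q^4+q^2$ and $(q^2-1)^2$. Fix an admissible $V$, and real points $q_0<q_1$ such that $V(q_0)$ and $V(q_1)$ are distinct and are not critical values.

\begin{defn}
A \define{complex classical path} of duration $t\in\CC$ is a holomorphic solution of $\ddot\gamma=-V'(\gamma)$ along some contour from $0$ to $t$, with $\gamma(0)=q_0$ and $\gamma(t)=q_1$. Its \define{action} is $S_\gamma=\int(\frac12\dot\gamma^2-V(\gamma))\,d\tau$. It is \define{nondegenerate} if $-\partial_\tau^2-V''(\gamma)$ has a Dirichlet Green's function $G_\gamma$ on the contour.
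\end{defn}

The contour need not be straight; the need for such paths was observed in \cite{FJP}. For a nondegenerate path, the \define{Feynman series} is
\begin{equation}\label{series}
U_\gamma=e^{iS_\gamma/\hbar}\left(\frac{-1}{2\pi i\hbar}\frac{\partial^2S_\gamma}{\partial q_0\partial q_1}\right)^{1/2}\sum_\Gamma\frac{(i\hbar)^{-\chi(\Gamma)}F_\gamma(\Gamma)}{|\Aut\Gamma|}=e^{iS_\gamma/\hbar}\sum_{k\ge0}a_k\hbar^{k-1/2}.
\end{equation}
Here $\Gamma$ runs over graphs whose vertices have valence at least three, and $\chi$ is the Euler characteristic. To compute $F_\gamma(\Gamma)$, put $V^{(j)}(\gamma(\tau))$ at each $j$-valent vertex and $G_\gamma$ on each edge, and integrate the vertex times along the contour. We choose either square root.

The main theorem of \cite{JF} says that, for real nondegenerate paths, $U_\gamma$ formally solves Schr\"odinger's equation in $(t,q_1)$. By time reversal it does so in $(t,q_0)$. Both statements extend to complex paths by analytic continuation.

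\begin{defn}
Let $|\theta|<\pi/2$. The series $U_\gamma$ is \define{Borel summable in direction $\theta$} if
\[ \widehat U_\gamma(\sigma)=\sum_k\frac{a_k\,\sigma^{k+9/2}}{\Gamma(k+11/2)} \]
converges near $0$ and continues analytically along $e^{i\theta}\RR_{>0}$ with at most exponential growth. Its \define{Borel sum} is
\[ \Ss_\theta U_\gamma=\hbar^{-6}e^{iS_\gamma/\hbar}\int_0^{e^{i\theta}\infty}e^{-\sigma/\hbar}\,\widehat U_\gamma(\sigma)\,d\sigma. \]
\end{defn}

Thus we sum $\hbar^6U_\gamma$ and divide by $\hbar^6$. Any larger power gives the same result.

\subsection{The main results}

\begin{thm}[Borel summability]\label{borel}
For all but countably many $\theta\in(-\pi/2,\pi/2)$ and every $t_*>0$ there is $\hbar_0>0$ such that the following holds for almost every $t\in\CC$ with $|t|\le t_*$. Every complex classical path of duration $t$ is nondegenerate, and paths with equal actions have the same Feynman series up to sign. Every $U_\gamma$ is Borel summable in direction $\theta$, and the integral $\Ss_\theta U_\gamma$ converges for $0<\hbar<\hbar_0$.
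\end{thm}

From now on we identify paths with equal actions.

\begin{thm}[The sum over paths]\label{main}
One can choose $\hbar_0$ in Theorem~\ref{borel} so that, for almost every $t$ with $|t|\le t_*$ and $\Im t<0$, there are integers $n_\gamma$ independent of $\hbar$ with
\begin{equation}\label{formula}
U(t,q_0,q_1)=\sum_\gamma n_\gamma\,\Ss_\theta U_\gamma\qquad(0<\hbar<\hbar_0).
\end{equation}
The sum converges absolutely. For each $L$, only finitely many paths have $n_\gamma\ne0$ and $\Im S_\gamma\le L$. Each $n_\gamma$ is given by the finite sum \eqref{ngamma}.
\end{thm}

The condition $\Im t<0$ is the usual $i\epsilon$ prescription. Some regularization is natural, since at real times $U$ is nowhere $C^1$ \cite{Yajima}. As $\hbar_0$ does not depend on $\Im t$, the real-time kernel at a fixed $\hbar<\hbar_0$ is the distributional boundary value in $t$ of the right side of \eqref{formula}. We make no claim about degenerate critical points or about higher dimensions.

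\subsection{Walls and monomials}

We absorb $\theta$ into the notation:
\[ u=e^{i\theta}/\hbar,\qquad T=ie^{-i\theta}t,\qquad Q(q)=2e^{-2i\theta}(V(q)-E),\qquad \alpha=\tfrac12+\tfrac1d,\qquad \EE=1+|E|. \]
The eigenvalue equation becomes $\psi''=u^2Q\psi$. Let $\Sigma_E$ be the curve $p^2=Q(q)$. We let $u$ range over a half-plane $\Re u\ge u_0$; the \define{physical} values have $\arg u=\theta$. The \define{height} of $\Phi\in\CC$ is $h(\Phi)=\Re(e^{i\theta}\Phi)$, so that $|e^{-u\Phi}|=e^{-h(\Phi)/\hbar}$ for physical $u$. Positive constants $c,C,M,u_0$ depend only on $V,q_0,q_1,\theta,t_*$, and $c_t,C_t$ may also depend on $t$.

A \define{trajectory} is a curve on which $p\,dq$ is real. A \define{connection} is a segment of a trajectory from a zero of $Q$ to another zero, or to $q_0$ or $q_1$. Its \define{period} is $Z=2\int p\,dq>0$, continued holomorphically in $E$. The \define{singular points} of the $E$-plane are the critical values of $V$ and the points $V(q_0),V(q_1)$.

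\begin{lemma}\label{walls}
For $\theta$ outside a countable set, no nonzero constant period of $p\,dq$ is real, and the following hold.
\begin{enumerate}
\item[(a)] The energies at which a connection exists form finitely many analytic arcs, the \define{walls}. Their finite endpoints are singular points or other points, called \define{joints}. On a wall, the periods of all connections are positive multiples of one period $Z$, and $Z'\neq0$.
\item[(b)] At a joint, the curves $\Im Z=0$ of any two incident walls are transversal, unless the two periods are proportional. The numbers $Z'$ of the incident walls lie in an open half-plane.
\item[(c)] Near a critical value there is a coordinate $z$ in which the walls are the two halves of $\Re z=0$, with $Z=2\pi|z|$. Near $V(q_i)$ there are three walls, with $Z\asymp|E-V(q_i)|^{3/2}$.
\item[(d)] Away from the joints and singular points, distinct walls are at least $c\EE^{-M}$ apart. Away from the singular points, $Z\asymp\EE^\alpha$.
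\end{enumerate}
\end{lemma}

Fix such a $\theta$. Joints and singular points are called \define{special}. Choose $\delta$ so that their $4\delta$-discs are disjoint and each meets only the incident walls. At a critical value we measure radii by $|z|$. The components of the complement of the walls are the \define{chambers}.

All walls and periods are definable in the o-minimal structure $\RR_{\mathrm{an,exp}}$ \cite{DM}. We use two consequences, both uniform over a finite-dimensional space of periods. A level curve meets a wall in boundedly many isolated points, and its length in $|E|\le R$ is at most $CR$.

For $E$ in a chamber, the trajectories through the zeros of $Q$ cut the $q$-plane into $d-1$ strips and $d+2$ half-planes \cite{Strebel,GMN,All}. Each runs between two of the $d+2$ asymptotic directions. They are the diagonals and sides, together called \define{edges}, of a triangulation of a $(d+2)$-gon with one zero in each triangle. The segments joining the two zeros on the boundary of each strip lift to a basis of $H_1(\Sigma_E)$.

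For each direction $a$, let $\psi_a\sim p_a^{-1/2}e^{-u\zeta_a}$ be the solution that decays in that direction. Here $p_a$ is the appropriate branch of $p$, and $\zeta_a$ is the termwise primitive of its Laurent series at infinity. The solution $\psi_a$ is entire in $E$ \cite{Sibuya}. Put
\[ W_{ab}=\frac{\psi_a\psi_b'-\psi_a'\psi_b}{2u},\qquad z_{ab}=\zeta_a+\zeta_b\quad\text{on the edge }ab. \]
For a side of the polygon, $W_{ab}$ is exactly a constant times $e^{-uz_{ab}}$, and $z_{ab}$ is independent of $E$. If $V$ is even, the Wronskians of an edge and its mirror image differ by a factor of the same kind. In that case we combine the two, and the \define{exponent} of an edge means the total exponent of the pair.

\begin{defn}
A \define{monomial} of a chamber is a function
\[ f=e^{-uET}\,\psi_a(q_1)\,\psi_b(q_0)\prod_{\text{edges }e}W_e^{n_e},\qquad n_e\in\mathbb Z, \]
that is unchanged when the $\psi$'s are rescaled separately. Here $a$ is an end of the edge containing $q_1$, and $b$ is an end of the edge containing $q_0$. Its \define{phase} is $\Phi_f=ET+\zeta_a(q_1)+\zeta_b(q_0)+\sum n_ez_e$. Monomials that differ by a sign are identified.
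\end{defn}

Let $\Ff$ be the finite-dimensional space spanned, modulo constants, by $E$ and by the integrals of $p\,dq$ from $q_0$ to $q_1$. Fix a norm on $\Ff$ over each chamber, and let $N(f)$ be the norm of $\Phi_f$. Write $\mathsf P=up+O(u^{-1})$ for the formal series such that $\mathsf P^{-1/2}e^{\pm\int\mathsf P\,dq}$ solve $\psi''=u^2Q\psi$.

\begin{lemma}\label{phases}
\begin{enumerate}
\item[(a)] We have $\Phi_f=ET+\int_\lambda p\,dq$ for a path $\lambda$ on $\Sigma_E$ from a point over $q_0$ to a point over $q_1$. Every homology class of such paths occurs. Inside the chamber, as $u\to\infty$,
\begin{equation}\label{wkb}
f\sim\pm\,u\,\bigl(\mathsf P(q_0)\mathsf P(q_1)\bigr)^{-1/2}\exp\Bigl(-uET-\int_\lambda\mathsf P\,dq\Bigr).
\end{equation}
\item[(b)] We have $N(f)\ge c$, and the exponents of the diagonals are at most $CN(f)$ in size. A monomial of a given chamber is determined by its phase.
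\item[(c)] On a wall, $f$ expands in monomials of the other side as
\begin{equation}\label{cross}
f=\sum_{k\in\NN^r}c_kf_k,\qquad \Phi_{f_k}=\Phi_f+\sum_ik_iZ_i,\qquad |c_k|\le C^{|k|}\binom{\lceil CN(f)\rceil+|k|}{|k|}.
\end{equation}
Here $r\le C$, $c_k\in\mathbb Z$, $c_0=\pm1$, and the $Z_i$ are fixed positive multiples of $Z$.
\end{enumerate}
\end{lemma}

A \define{saddle} is a monomial together with a critical point of its phase. With $p=-ie^{-i\theta}\dot q$ we have $\Phi_f'=ie^{-i\theta}(t-\int_\lambda dq/\dot q)$. So by (a) the saddles are the complex classical paths of duration $t$, and at a saddle $e^{-u\Phi_f}=e^{iS_\gamma/\hbar}$.

Near a critical value, let $e$ be the diagonal whose strip collapses on the \define{right} side $\Re z>0$. Let $e'$ be the diagonal that replaces it on the left.

\begin{lemma}\label{bounds}
Let $\Re u\ge u_0$.
\begin{enumerate}
\item[(a)] On closed chambers, at distance at least $\delta/2$ from the critical values,
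\[ W_{ab}=\pm i\,e^{-uz_{ab}}\bigl(1+O(1/\Re u)\bigr),\qquad|\psi_a(q_i)|\le C|u|\,|e^{-u\zeta_a(q_i)}| \]
for the factors of monomials. The cross-ratio $W_{ab}W_{cd}/W_{ad}W_{bc}$ of a quadrilateral of the triangulation has leading coefficient $+1$.
\item[(b)] In the $4\delta$-disc of a critical value, the same estimates hold for all factors except $W_e$ and $W_{e'}$. The cross-ratio of their quadrilateral, or its inverse, is $X=e^{2\pi iw}$ with $w=uz+O(1/|u|)$, and
\[ W_e=\eta\,e^{-ug}\frac{u^w}{\Gamma(\frac12+w)},\qquad W_{e'}=\eta'e^{-ug'}\frac{u^{-w}}{\Gamma(\frac12-w)}. \]
Here $g,g'$ are holomorphic functions of $E$ alone, and $c\le|\eta|,|\eta'|\le C$.
\end{enumerate}
\end{lemma}

It is convenient to make $w=uz$ exact. Define $\iota_u(E)$ near each critical value by $w(\iota_u(E),u)=uz(E)$, and cut off $\iota_u(E)-E=O(|u|^{-2})$ between the radii $2\delta$ and $3\delta$. Elsewhere let $\iota_u$ be the identity. Put
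\[ \omega_f=\iota_u^*(f\,dE). \]
These forms are closed and depend holomorphically on $u$. For them, \eqref{cross} converges on every wall at which we use it: within radius $2\delta$ of a critical value it is a binomial series in $e^{-2\pi u|z|}$, and near $V(q_i)$ it is finite.

Let $\psi_\pm$ be the solutions that decay at $\pm\infty$. Let $\Cc$ be the contour $\Re E=E_*+|\Im E|^{2d/(2d-1)}$, oriented clockwise around the spectrum. We take $E_*$ very negative and such that $\Cc$ contains no arc of a wall. The formula for the resolvent kernel gives, for $\Im t<0$,
\begin{equation}\label{resolvent}
U=\frac{e^{-2i\theta}u}{2\pi i}\int_\Cc e^{-uET}\,\frac{\psi_+(q_1)\psi_-(q_0)}{W_{+-}}\,dE.
\end{equation}

\begin{lemma}\label{initial}
For small $\hbar$, on each arc of $\Cc$ in a chamber, the integrand of \eqref{resolvent} is a convergent series of monomials with integer coefficients. The series splits into orders $k\ge0$. The absolute values of the coefficients of order $k$ add up to at most $C^{k+1}$, and the monomials of order $k$ satisfy
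\[ N(f)\le C(k+1),\qquad h(\Phi_f(E))\ge ck+c_t|E|-C_t. \]
\end{lemma}

\subsection{Broken lines}

\begin{defn}
A \define{broken line} $\ell$ starts at a point $E_0$ with a monomial $f_0$. While it carries the monomial $f$, it follows a curve on which $\Im\Phi_f$ is constant and $\Re\Phi_f$ increases. On meeting a wall it crosses and continues with one term $f_k$ of \eqref{cross}. Its \define{coefficient} $c(\ell)$ is the product of the chosen $c_k$. Its \define{level} is the constant value of $\Im\Phi$, and its \define{gain} is the total increase of $\Re\Phi$. We require that it cross walls transversally and avoid special points and saddles, except that it may start or end at a saddle.
\end{defn}

The map $\Im\Phi_f$ is the same on a wall for $f$ and for all $f_k$. Hence all the $f_k$ do cross in the same direction as $f$.

A level is \define{regular} if no phase attains it at a saddle, at a special point, at an intersection of $\Cc$ with a wall, or at a critical point of $\Im\Phi_f$ on a wall or on $\Cc$. We call $t\neq0$ \define{generic} if three conditions hold:
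\begin{enumerate}
\item[(i)] no $\Im\Phi_f$ is constant on an arc of a wall or of $\Cc$;
\item[(ii)] every classical path gives a nondegenerate saddle inside a chamber and off $\Cc$;
\item[(iii)] the level of each saddle is irregular only because of that saddle.
\end{enumerate}

Almost every $t$ is generic. Indeed, for a given $f$ and arc, (i) fails on at most a line. Each phase has a nonconstant derivative, so a saddle $E_\gamma(T)$ is a nonconstant holomorphic function of $T$; and only countably many durations occur at a singular energy. This gives (ii). For (iii), the level of $\gamma$ has differential $\Im(E_\gamma\,dT)$. Any other irregular level has differential $\Im(E\,dT)$, with $E$ the point where it is attained. If the two agree on an open set, then $E=E_\gamma$ there. So $E$ is a saddle of a phase that differs from that of $\gamma$ by a real constant. That constant is zero by Lemma~\ref{walls}, and the saddles coincide. There are countably many conditions, each definable, so the exceptions form a null set.

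From now on $t$ is generic. This already gives the first two assertions of Theorem~\ref{borel}, once we identify the series in Section~\ref{identify}.

A \define{visit} of $\ell$ to a special point begins when $\ell$ enters its $\delta$-disc, or starts there. It ends when $\ell$ next leaves the $2\delta$-disc. Write $N_*$ for the value of $N$ at the beginning of a visit. During a visit to a critical value we label the sides so that the monomial contains $W_e^{-m}$ on the right and $W_{e'}^m$ on the left, with $m\ge0$. Put
\[ s(w)=\Gamma(\tfrac12+w)\,e^{w-w\log w}/\sqrt{2\pi}. \]

\begin{lemma}\label{count}
Let $\ell$ be a broken line from $(E_0,f_0)$ to $(E,f)$, and let $\Lambda=N(f_0)+\operatorname{gain}(\ell)$.
\begin{enumerate}
\item[(a)] We have $|c(\ell)|\le\pi(\ell)e^{C\Lambda}$. The weight $\pi(\ell)$ depends only on the start and on the sequence of chosen terms, and for a given start and initial direction $\sum\pi\le2$.
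\item[(b)] There are at most $C\Lambda$ crossings, and $|E|\le|E_0|+C_t\Lambda^M$. The norm of the vector $(n_e)$ grows by at most a factor $e^{C\Lambda}$.
\item[(c)] At $E$ we have $|\omega_f|\le|u|^2e^{C\Lambda}|e^{-u\Phi_f}|\,|dE|$ for $\Re u\ge u_0$. On the right side during a visit to a critical value, an extra factor $|s(uz)|^m$ is needed. That factor can be dropped when $|\arg u|\le\frac12(|\theta|+\frac\pi2)$.
\end{enumerate}
\end{lemma}

Two descent curves leave a saddle $\gamma$. The \define{thimble} $\Theta_\gamma$ is the sum of all segments of broken lines that start along them, each carrying its monomial and coefficient. One of the two trees is oriented outward and the other inward. We put
\[ K_\gamma(u)=\frac{e^{-2i\theta}u}{2\pi i}\int_{\Theta_\gamma}\omega. \]
We shall prove that $K_\gamma=\Ss_\theta U_\gamma$, for the right orientation. The integers in Theorem~\ref{main} are
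\begin{equation}\label{ngamma}
n_\gamma=\sum_{\ell\colon\Cc\to\gamma}\pm\,c_0(\ell)\,c(\ell).
\end{equation}
The sum is over broken lines that start on $\Cc$ with a term of Lemma~\ref{initial}, of coefficient $c_0(\ell)$, and end at $\gamma$. The sign is the sign of $d\Im\Phi$ along $\Cc$ at the start, times $+1$ or $-1$ according to which of the two incoming curves $\ell$ arrives on. The choice of which is $+1$ goes with the orientation of $\Theta_\gamma$.

\section{Proofs of the lemmas}\label{lemmas}

\subsection{Proof of Lemma \ref{walls}}

The flat metric $|p\,dq|$ on the $q$-plane is complete and CAT(0), so geodesics are unique. Hence, locally in $E$, only finitely many periods can belong to connections. This is also true near $E=\infty$. There, rescaling $q$ by $|E|^{1/d}$ makes $Q$ a small perturbation of a polynomial with simple zeros, and the periods are $E^\alpha$ times convergent series in $E^{-1/d}$.

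A period is $e^{-i\theta}$ times a function independent of $\theta$. So we may discard countably many $\theta$ and assume the following. No nonzero constant period is real. No period is positive at a zero of its derivative. No connection exists at a singular point.

Consider finitely many periods, and the subanalytic set where their arguments agree and $0$ lies in the convex hull of the gradients of the arguments. Along a smooth stratum of this set, the differentials of the arguments agree with each other, hence with the vanishing convex combination. So the common argument takes only countably many values on the set.

Next take two nonproportional periods. The gradients of their arguments are equal only at isolated points. Where the arguments agree and the gradients are parallel but unequal, the common argument has a critical point on the smooth curve of agreement. Again only countably many values occur. Discarding all these values gives (b).

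A connection persists along its curve $\Im Z=0$ until a zero hits it, which happens at an intersection with another such curve. This gives (a). Near a singular point only the short connection, or its mirror image, can occur, and its period has the form in (c). Part (d) follows from the Puiseux expansions at infinity. \qed

\subsection{Proof of Lemma \ref{phases}}

(a) Each $\zeta_a$ is an integral from the end $a$ of $\Sigma_E$. Invariance under rescaling says that these ends cancel, and it forces $\sum n_e=-1$. Each $z_e$ contributes to the boundary a pair of points $(q,p),(q,-p)$. Such a pair can be moved anywhere by a chain invariant under $p\mapsto-p$, which has zero integral. Moving all pairs over $q_0$ leaves a chain with boundary $(q_1,p_a)-(q_0,-p_b)$. This chain is homologous to a path $\lambda$. The choices of $a,b$ give all endpoints, and multiplying by cross-ratios adds a basis of $H_1(\Sigma_E)$.

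Formula \eqref{wkb} is the product of the WKB expansions of the factors. The leading coefficient of each $W_e$ has square $-1$ and $\sum n_e=-1$, so the prefactor is correct up to sign.

(b) Continue $\Phi_f$ to $V(q_1)$ along a fixed path. The coefficient of $(E-V(q_1))^{3/2}$ is a linear functional on $\Ff$. It takes two opposite nonzero values on phases, according to the choice of $a$. So $N(f)\ge c$ and the phase determines $a$. In the same way it determines $b$.

It remains to see that the $z_e$ of the diagonals are linearly independent modulo constants. (If $V$ is even, we consider only combinations invariant under the mirror symmetry.) The function $\sum n_ez_e$ is a regularized integral over a relative cycle $\mu$. By the Picard--Lefschetz formula, its variation around a critical value is $\langle\mu,\kappa\rangle\oint_\kappa p\,dq$, up to sign, where $\kappa$ is the vanishing cycle. For a mirror pair of critical points it is twice this. If the function is constant, then $\mu$ is orthogonal to all vanishing cycles. These span $H_1(\Sigma_E)$, and the lifted diagonals are dual to the basis described in Section~2.3. So all $n_e$ vanish.

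This bounds the exponents. It also shows that two monomials with the same phase have a constant ratio, which is $\pm1$ by \eqref{wkb}.

(c) If a single connection appears on the wall, then either a diagonal flips or $q_i$ passes from an edge $ab$ to an edge $ac$. The corresponding identities are
\begin{equation}\label{plucker}
W_{ac}W_{bd}=W_{ab}W_{cd}+W_{ad}W_{bc},\qquad W_{ac}\psi_b=W_{ab}\psi_c+W_{bc}\psi_a.
\end{equation}
Each writes an old factor as a product of new factors with the same total phase, times $1+X$, where $X$ has phase $Z$.

If several connections appear together, perturb $Q$, $q_0$ and $q_1$ among all polynomials and points. The crossing then becomes a bounded sequence of these moves, whose periods are sums of periods of the connections. So each old factor is a product of new ones times a power series in $X_1,\dots,X_r$ with constant term $1$. This series comes from a finite list of rational functions, so it and its inverse are majorized by $(1-C\sum X_i)^{-1}$. Raising to the exponents bounded in (b) gives \eqref{cross}. \qed

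\subsection{Proof of Lemma \ref{bounds}}

We use the Liouville--Green estimate \cite[Ch.~6, \S11]{Olver}. Along a path from the end $a$ on which $\Re(u\zeta_a)$ is monotone, $\psi_a$ and $\psi_a'$ have their WKB forms with relative error $e^{O(\mathcal V/|u|)}-1$. Here $\mathcal V$ is the integral along the path of the absolute value of the Schwarzian derivative of $q(\zeta)$.

Flat discs containing no zero are embedded. So Nehari's bound for univalent functions shows that the Schwarzian is at most $6/\mathrm{dist}^2$, where dist is the flat distance to the zeros. On a geodesic that stays at distance $D$ from the zeros we therefore have $\mathcal V\le C/D$.

(a) Suppose $\arg u\ge0$; the other case is symmetric. There are boundedly many straight segments joining a zero to another zero or to $q_i$. Choose $\varphi\in[\pi/8,3\pi/8]$ so that the curves on which $e^{i\varphi}p\,dq$ is real make an angle at least $c$ with all of them. The strips of this rotated foliation have width at least $c$, and $\Re(u\zeta)$ is monotone on its leaves. So the estimate for $W_{ab}$ holds for the edges of the rotated triangulation.

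Now turn $\varphi$ back to $0$. After a small perturbation of $Q$ and $q_i$, there are boundedly many moves \eqref{plucker}, occurring one at a time. A move at the angle $\varphi'$ has
\[ \Re(uZ)\ge|Z|\cos\varphi'\,\Re u. \]
For a flip $|Z|\ge c$, so $X=O(e^{-c\Re u})$ and the estimate passes to the new edge. The constants are uniform, so the estimate extends to closed chambers by continuity. This argument applies to any compact family of polynomials with simple zeros.

The same argument gives $|\psi_a(q_i)|\le C|p|^{-1/2}|e^{-u\zeta_a}|$ when $q_i$ is at flat distance at least $1/|u|$ from the zeros, since only $|e^{-uZ}|\le1$ is needed. The remaining energies form a small disc about $V(q_i)$. On that disc, multiply $\psi_a(q_i)$ by the holomorphic function $e^{u\zeta_a(\text{zero})}$ and apply the maximum principle.

For the sign of the cross-ratio, continue $p^{1/2}$ once around the quadrilateral, and write $\psi_a\approx c_ap^{-1/2}e^{\mp u\int p}$. The leading coefficients of $W_{ab},W_{bc},W_{cd}$ are $c_ac_b,\ -c_bc_c,\ c_cc_d$. Two zeros are enclosed, so $p^{1/2}$ returns with the opposite sign, and $W_{ad}$ has coefficient $-c_ac_d$. The ratio is $+1$.

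(b) There is no connection at the critical value. So all other strips have width at least $c$ on the disc, and the trajectories through $q_0,q_1$ stay away from the zeros. The Liouville--Green estimate then applies directly, with error $O(1/|u|)$. This gives the first assertion and the form of $X$.

The local model $\int\sqrt{\xi^2+2z}\,d\xi$ shows that $z_e=g+z(\log z-1)$ and $z_{e'}=g'-z(\log(-z)-1)$, with $g,g'$ holomorphic. By \eqref{plucker}, $W_eW_{e'}$ is a nonvanishing function times $1+e^{2\pi iw}$. So each point $w=j\in\frac12+\mathbb Z$ is a simple zero of exactly one of $W_e,W_{e'}$.

Which one it is does not depend on $u$, by continuity, so we may let $u\to+\infty$ with $j$ fixed. Rescale $q$ by $u^{-1/2}$ about the critical point. The equation converges to Weber's equation. By the Liouville--Green estimate along the four separatrices, the suitably normalized $\psi_a$ converge to its four decaying solutions. Their diagonal Wronskians are nonzero multiples of $1/\Gamma(\frac12+w)$ and $1/\Gamma(\frac12-w)$. So $W_e$ has the zeros with $j<0$, and $W_{e'}$ those with $j>0$.

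The functions $\eta,\eta'$ defined by the stated formulas are therefore holomorphic and nonvanishing on the disc. On the right half of the boundary circle, $w$ is at distance at least $cu_0$ from the negative axis. There $\eta^{\pm1}$ is bounded, by (a) and Stirling's formula. Likewise $\eta'^{\pm1}$ is bounded on the left half. By \eqref{plucker} and the reflection formula for $\Gamma$, $(\eta\eta')^{\pm1}$ is bounded on the whole circle. The maximum principle finishes the proof. \qed

\subsection{Proof of Lemma \ref{initial}}

Order the directions cyclically. By \cite{Sch}, every $W_{ab}$ with $a<b$ is a Laurent polynomial in the $W_e$ with positive integer coefficients, and the ratio of any two of its terms is a product of powers of cross-ratios. By the second identity in \eqref{plucker}, the numerator of \eqref{resolvent} is then a finite sum of terms of the required shape. Write $W_{+-}=\pm\sum c_jm_j$ with $c_j>0$.

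Rescale $q$ and let $E\to\infty$ in a direction $\varphi\in(0,2\pi)$. The potential tends to a positive multiple of $q^d$, and the energy to $e^{i\varphi}$. In this limiting problem, $\Re\sqrt{V-E}>0$ on the real axis. So the Liouville--Green estimate shows that $W_{+-}$ is asymptotic to a single exponential, with coefficient of modulus one, as $\hbar\to0$.

By Lemma~\ref{bounds}(a), all the $m_j$ have the same leading coefficient, so they cannot cancel. Hence exactly one term $m_0$ has least height, and $c_0=1$.

The phase of $m_j/m_0$ is $\kappa_jE^\alpha+O(|E|^{\alpha-1/d})$. We have just shown that $h(\kappa_je^{i\alpha\varphi})>0$ for the directions $\varphi\in(0,2\pi)$ of the chamber. As a function of $\varphi$ this is a sinusoid, so it is at least $c\min(\varphi,2\pi-\varphi)$. On $\Cc$ that minimum is at least $c|E|^{-1/2d}$. So $m_j/m_0$ has height at least $c$ on $\Cc$, once $|E_*|$ is large.

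Expand $1/W_{+-}$ as a geometric series, and let $k$ be the order in that series. The terms of order $0$ have phases $ET+O(|E|^\alpha)$. Since $h(ET)=\Re(iEt)\ge c_t|E|-C_t$ on $\Cc$ and $\alpha<1$, the bounds follow. \qed

\subsection{Proof of Lemma \ref{count}}\label{countproof}

Call the choice of $f_k$ at a crossing a \define{kick}, of size $|k|$ and cost $\sum k_iZ_i$. The gain of a stretch of $\ell$ includes the costs of its kicks. At distance at least $\delta/2$ from the singular points, the cost is at least $c|k|\EE^\alpha$.

\medskip\noindent\emph{Step 1: motion produces gain.}
Let $E$ be at distance at least $\delta$ from the singular points, and let $\rho\le\delta/2$. We claim that a stretch that starts or ends at $(E,f)$ and leaves the disc of radius $\rho$ about $E$ has
\begin{equation}\label{gain}
\operatorname{gain}\ge cN(f)\,(\rho/\EE)^M.
\end{equation}
Continue $\Phi=\Phi_f$ over the disc, and cut the stretch where it leaves. The current phase differs from $\Phi$ by the kicks, which are bounded on the disc by $C$ times their cost. So the oscillation of $\Phi$ on the stretch is at most $C$ times the gain.

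There is $M_0$ such that
\[ \max_{1\le j\le M_0}|\Phi^{(j)}(E)|\ge cN\EE^{-M_0},\qquad |\Phi^{(M_0+1)}|\le CN\text{ on the disc}. \]
For bounded $E$ this follows by compactness. For large $E$ it holds because the Wronskian of the derivatives of a basis of $\Ff$ is a nonzero Puiseux series.

For $\rho'\le\rho$ the stretch contains points at each distance $j\rho'/M_0$ from $E$, $0\le j\le M_0$. Lagrange interpolation at these points gives
\[ cN\EE^{-M_0}\rho'^{M_0}\le C\operatorname{gain}+CN\rho'^{M_0+1}. \]
Taking $\rho'=c\rho\EE^{-M_0}$ proves \eqref{gain}.

\medskip\noindent\emph{Step 2: sizes.}
Apply \eqref{gain} backward along $\ell$ with $\rho=\delta/2$. This gives $N\le C\Lambda$ at bounded $E$ outside visits to singular points. The stretches just before different visits are disjoint, so it also gives
\begin{equation}\label{visits}
\sum_{\text{visits}}N_*\le C\Lambda.
\end{equation}
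The monodromy of $\Ff$ at infinity is finite. So near infinity $N$ grows, up to a bounded factor, only through kicks, and $N\le C\Lambda$ there too. Where $|E|^{1-\alpha}\ge C_t\Lambda$ we have $|\Phi'|\ge|T|/2$. This gives the bound on $|E|$.

\medskip\noindent\emph{Step 3: one wall.}
Suppose a stretch lies in a disc without singular points and crosses only one curve $\Im Z=0$. We claim that it has at most $C$ crossings.

Its phases are $\Phi+\kappa Z$, with $\kappa$ real and nondecreasing. So its crossing points lie in a fixed set of at most $C$ points, where $\Im\Phi$ equals the level. Suppose it passes through $P_0,P_1,\dots,P_n=P_0$, with parameter $\kappa_l$ between $P_l$ and $P_{l+1}$. Adding the gains of these segments gives
\[ 0<\sum_{l=0}^{n-1}\kappa_l\bigl(Z(P_{l+1})-Z(P_l)\bigr)=-\sum_{l=1}^{n-1}(\kappa_l-\kappa_{l-1})\bigl(Z(P_l)-Z(P_0)\bigr). \]
So between two passages through a point there is a passage through a point with smaller $Z$. This bounds the number of crossings by $2^C$.

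\medskip\noindent\emph{Step 4: visits to singular points.}
During a visit to $V(q_i)$, the phase is a fixed holomorphic function plus one of the two branches of a fixed function of order $(E-V(q_i))^{3/2}$. There are at most $C$ possible pairs of a crossing point and a branch. None occurs twice, since $\Re\Phi$ increases. The coefficients are $\pm1$, and $N\le CN_*$.

During a visit to a critical value we have $m\le CN_*$, and
\begin{equation}\label{velocity}
\partial_z\Phi=\phi(z)-m\log(\pm z)+i\kappa\qquad\text{on }\pm\Re z>0.
\end{equation}
Here $\phi=O(N_*)$ is a fixed holomorphic function, and $\kappa$ is a real constant that depends on the segment. So $\Im\Phi$ on the wall is the same throughout the visit, and again there are at most $C$ possible crossing points.

Suppose a segment from $iy$ to $iy'$, with $yy'<0$, is used twice on the same side, with constants $\kappa$ and $\kappa'$. The second time, $\Re\Phi$ is larger at both ends. Then $(\kappa-\kappa')y$ and $(\kappa-\kappa')y'$ are both positive, which is impossible. So $\ell$ switches between the two half-walls boundedly often. Step 3 applies to each run on one half-wall. Hence a visit has at most $C$ crossings.

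A crossing from left to right produces $(1+X^{\pm1})^m$. A crossing from right to left produces $(1+X^{\pm1})^{-m}$. The direction of motion is $\overline{\partial_z\Phi}$, so by \eqref{velocity} the second kind requires
\begin{equation}\label{wrong}
m\log(1/|z|)\le CN_*.
\end{equation}
In the two cases, $\sum_k|c_k|e^{-2\pi k|z|}$ equals at most $2^m$ and $(1-e^{-2\pi|z|})^{-m}$ respectively. So in both cases
\begin{equation}\label{kraft}
\sum_k|c_k|\,e^{-2\pi k|z|}\le e^{CN_*}.
\end{equation}

\medskip\noindent\emph{Step 5: the other crossings.}
Number them by $j$. Let $N_j$ be the value of $N$ before the $j$th one, $k_j$ the size of its kick, and $c_j$ its coefficient. We must show that $\sum\log|c_j|\le C\Lambda$. By \eqref{cross}, for every $y\in(0,1]$,
\begin{equation}\label{entropy}
\log|c_j|\le Ck_j+k_j\log(1/y)+CN_jy.
\end{equation}
Outside visits put $y_j=\EE^{-M}$. During a visit to a joint $P$ put $y_j=g_j^M$, where
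\[ g_j=\min\bigl(1,\ |\Phi'(P)|/N_j\bigr) \]
and $\Phi$ is the phase before the kick. We claim that, for $M$ and $C_0$ large, a stretch that begins with the $j$th kick and contains $C_0$ crossings has gain at least $cN_jy_j$.

Outside visits this follows from Step 3, Lemma~\ref{walls}(d) and \eqref{gain}: the stretch must travel at least as far as the distance to another wall.

Near a joint, suppose the gain is smaller, with $c$ small. By \eqref{gain} the stretch stays within $\epsilon g_j$ of its start, where $\epsilon$ is as small as we like. If the start is at least $C_1\epsilon g_j$ from $P$, with $C_1$ large, transversality shows that the stretch meets only one wall. Step 3 then applies. Otherwise the whole stretch lies within $O(\epsilon g_j)$ of $P$, and the total size of its kicks is much less than $N_jg_j$. So its direction stays within a small angle of $\overline{\Phi'(P)}$. It therefore crosses every curve $\Im Z=0$, except possibly one, at most once. Step 3 applies between those crossings. In both cases there are fewer than $C_0$ crossings, which proves the claim.

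Each part of $\ell$ lies in at most $C_0$ such stretches. For the last $C_0$ crossings we use $N_j\le C\Lambda$. Hence
\[ \sum_jN_jy_j\le C\Lambda. \]
Now apply \eqref{entropy} with $y=\max(y_j,\min(1,k_j/N_j))$. The first and third terms add up to at most $C\Lambda$. Outside visits, the middle term is at most $Mk_j\log\EE$, which is bounded by $C$ times the cost.

It remains to bound the middle terms in a visit to a joint $P$. Let $K$ be the total size of the kicks in the visit. Throughout it, $N\le\bar N:=C(N_*+K)$. By Lemma~\ref{walls}(b) there is a unit complex number $\xi$ with $\Re(\xi Z'(P))>0$ for all incident walls. So the $j$th kick moves $x=\Re(\xi\Phi'(P))$ to the right, through an interval $I_j$ of length comparable to $k_j$. These intervals are disjoint and lie in $|x|\le C\bar N$. On $I_j$ we have $\max(g_j,k_j/N_j)\ge c|x|/\bar N$. Therefore
\[ \sum_jk_j\log(1/y)\le C\int_{|x|\le C\bar N}\log\frac{C\bar N}{|x|}\,dx\le C(N_*+K). \]
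Summing over visits and using \eqref{visits} gives $\sum\log|c_j|\le C\Lambda$.

\medskip\noindent\emph{Step 6: conclusion.}
There are at most $C\Lambda$ visits, and at most $C\Lambda$ nonzero kicks outside visits to singular points. Between kicks $\ell$ follows one level curve. This meets the walls boundedly often in each small disc, and in a fixed neighborhood of infinity. Passing through one of these regions to the next gains at least $c$. So there are at most $C\Lambda$ crossings.

Each crossing multiplies the norm of $(n_e)$ by at most $C$ and adds at most $C|k|$. Moreover $|k|\le e^{C\Lambda}$, by \eqref{wrong} and the bound on the cost. This proves (b).

Give a crossing in a visit to a critical value the weight $\frac12|c_k|e^{-2\pi k|z|}$, divided by the sum in \eqref{kraft}. Give any other crossing the weight $2^{-1-r-|k|}$. Let $\pi(\ell)$ be the product of the weights. The weights at each crossing add up to at most $\frac12$, so $\sum\pi\le2$. Part (a) now follows from \eqref{visits}, \eqref{kraft}, Step 5 and (b).

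Finally, (c) follows from Lemma~\ref{bounds} and $N\le C\Lambda$, except during visits to critical values. There the monomial is a power of $X$ times factors with exponents at most $CN_*$. After pulling back by $\iota_u$, we have $X=e^{2\pi iuz}$ exactly. The collapsing edge contributes $s(uz)^m$ on the right and $s(-uz)^{-m}$ on the left. Stirling's formula and the identity
\begin{equation}\label{reflect}
s(w)\,s(-w)\,(1+e^{\pm2\pi iw})=1\qquad(\pm\Im w\ge0)
\end{equation}
show that $1/s$ is bounded for $|\arg w|\le\pi$, and that $s$ is bounded in each smaller sector. \qed

\section{Proof of Theorem \ref{borel}}\label{borelproof}

Fix a saddle $\gamma$, and let $\Phi_\gamma$ be the value of its phase.

\subsection{A bound in the half-plane}

We first show that, for a $u_0$ independent of $\gamma$,
\begin{equation}\label{halfplane}
|K_\gamma(u)|\le C_\gamma|u|^3|e^{-u\Phi_\gamma}|\qquad(\Re u\ge u_0).
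\end{equation}
On $\Theta_\gamma$ we have $|e^{-u\Phi}|=|e^{-u\Phi_\gamma}|\,e^{-\Re u\cdot\operatorname{gain}}$. So \eqref{halfplane} follows from Lemma~\ref{count} once we deal with the factor $|s(uz)|^m$, where $m>0$.

For $\Re z\ge0$, the point $uz$ is at distance at least $|z|$ from the negative axis. So \eqref{reflect} gives $|s(uz)|\le C/|z|$. Put $r_0=e^{-C_1N_*/m}$, with $C_1$ large. For $|z|\ge r_0/2$ the factor is at most $e^{CN_*}$, which is harmless.

We claim that wherever $|z|\le10r_0$, the motion is within an angle $\pi/16$ of the positive real direction. By \eqref{velocity}, the horizontal velocity there is at least $(C_1-C)N_*$. The vertical velocity is $v+O(N_*)$, where $v$ is the sum of $\pm2\pi k$ over the right-to-left kicks so far, with the sign of $\Im z$ at the kick.

Suppose that $|v|$ ever exceeds a large multiple of $N_*$. At the first kick where it does, the vertical velocity points away from the real axis. From then on it can only be reinforced, so $|\Im z|$ increases for the rest of the visit. By \eqref{wrong}, $\ell$ then stays outside $|z|\le10r_0$. This proves the claim.

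So a segment on the right that reaches $|z|<r_0/2$ starts either at $\gamma$ or at a left-to-right crossing $z_1$ with $|z_1|\le r_0$. The first case does not occur, because $\partial_z\Phi\ne0$ in this region. In the second case the parent $f$ splits into $m+1$ terms $f_k$, all moving to the right.

Let $\Im u\ge0$; the other case is symmetric. By Cauchy's theorem we may replace these $m+1$ segments, up to the line $\Re z=r_0$, by the following. First take one straight segment from $z_1$ in the direction $e^{-i\pi/4}$, carrying $\sum c_kf_k=f$. Then, for each $k$, take a vertical segment up to the original curve, carrying $c_kf_k$.

On the straight segment, $\Re(u\Phi_{f_k})$ increases for every $k$. By \eqref{reflect}, $|\omega_f|\le|u|^2e^{C\Lambda}\max_k|e^{-u\Phi_{f_k}}|\,|dE|$ there, with no extra factor.

On the vertical segments $|z|\ge r_0$. Also $\Re\Phi_{f_k}\ge\Re\Phi_f(z_1)$, as one sees along a chord from $z_1$. Since $\Im\Phi_{f_k}$ increases upward and equals the level at the top, $\Im\Phi_{f_k}\le\Im\Phi_f(z_1)$. So $|e^{-u\Phi_{f_k}}|\le|e^{-u\Phi_f(z_1)}|$.

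The modified pieces thus obey the same bound as all the others. This proves \eqref{halfplane}.

By Laplace inversion,
\begin{equation}\label{laplace}
\hbar^6e^{u\Phi_\gamma}K_\gamma(u)=\int_0^\infty e^{-u\sigma}\rho(\sigma)\,d\sigma,
\end{equation}
where $\rho$ is $C^1$, vanishes at $0$, and is $O(e^{u_0\sigma})$. It remains to show that $\rho$ is analytic on $(0,\infty)$, and that near $0$ it is the Borel transform of $U_\gamma$.

\subsection{Analyticity along the ray}

Choose allowed angles $\theta'$ that tend to $\theta$ from both sides. We may assume that $t$ is generic for all of them. Fix $L$.

The part of $\Theta_\gamma$ with gain at most $L+2$ is a finite tree. It avoids the special points and crosses the walls transversally. So for $\theta'$ close to $\theta$, the corresponding part of the $\theta'$-thimble is a small deformation of it, carrying the same functions.

By Cauchy's theorem and \eqref{cross}, the two integrals differ only by terms with gain about $L+2$ or more. The same is true of the effect of $\iota_u$. Lemma~\ref{count} bounds those terms. Hence the left sides of \eqref{laplace} for $\theta$ and $\theta'$ differ by $O(e^{-Lu})$ as $u\to+\infty$.

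Let $\mu$ be the difference of the two densities, placed on their rays in the $\sigma$-plane and cut off at $\Re\sigma=L$. Its Laplace transform $\widetilde\mu(u)$ is $O(e^{-Lu})$. For $\Re x<0$,
\[ \int\frac{\mu(d\sigma)}{\sigma-x}=\int_0^\infty e^{ux}\,\widetilde\mu(u)\,du, \]
and the right side is holomorphic for $\Re x<L$. Subtract it from the left side. The result vanishes outside the triangle between the two rays. By Plemelj's formula, its values inside are a holomorphic function whose boundary values are the two densities, up to a common factor $\pm2\pi i$.

We do this on both sides of $\theta$ and apply Morera's theorem. Then $\rho$ is analytic on $(0,L)$, and $L$ was arbitrary.

\subsection{Identification of the series}\label{identify}

The expansion \eqref{wkb} is Gevrey-1, uniformly for $E$ near the saddle. This is known \cite{Nemes,Nik}, and it also follows from what we have proved. Turn the foliation through a full circle, stopping at finitely many directions with no connection. In each direction the monomial with the given phase has $e^{u\Phi}f$ bounded on a half-plane. By \eqref{cross}, consecutive ones differ by $O(e^{-c|u|})$. The Ramis--Sibuya theorem \cite{LR} says that bounded functions on a cover by sectors with such differences have a common Gevrey-1 expansion.

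In a Morse coordinate at the saddle, Laplace's method now gives a Gevrey-1 expansion $\widetilde U_\gamma$ of $K_\gamma$. So its Borel transform converges near $0$. The truncated Laplace integral of that transform agrees with \eqref{laplace} up to $O(e^{-cu})$, and therefore the transform equals $\rho$ near $0$.

We show that $\widetilde U_\gamma=\pm U_\gamma$. The series $\widetilde U_\gamma$ is the formal stationary phase integral of \eqref{wkb}. As such it makes sense for every polynomial potential, of any degree. It solves Schr\"odinger's equation in $(t,q_1)$ and in $(t,q_0)$.

Let $v_0,v_1$ be the end velocities and $\tau(E)=\int_\lambda dq/\dot q$. The square of the leading amplitude of $\widetilde U_\gamma$ is
\[ \frac{-1}{2\pi i\hbar\,v_0v_1\tau'(E)}=\frac{-1}{2\pi i\hbar}\frac{\partial^2S_\gamma}{\partial q_0\partial q_1}, \]
as in \eqref{series}. So the leading terms agree, for the right orientation.

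Divide both series by the leading term, and let $b_k,\tilde b_k$ be the resulting coefficients. Suppose they agree below order $k$ for all polynomial potentials and all paths. The transport equations then show that $b_k-\tilde b_k$ does not change when either endpoint slides along $\Sigma_E$. So it depends only on $V$ and $E$, and it can be computed on short paths starting at any point.

On short paths, $b_k$ and $\tilde b_k$ are meromorphic in $q_1-q_0$. Their constant Laurent coefficients depend only on $v_0$ and on the Taylor coefficients of $V$ at $q_0$ up to an order fixed by $k$. Replace $V$ by a polynomial with the same Taylor coefficients at $q_0$ that vanishes to that order at some other point. It follows that $b_k-\tilde b_k$ has the same value as for $V=0$.

For $V=0$ there are no nontrivial diagrams, and the integral of \eqref{wkb} is Gaussian in $p$. So the difference is $0$. By induction $\widetilde U_\gamma=U_\gamma$.

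Thus $U_\gamma$ is Borel summable and $\Ss_\theta U_\gamma=K_\gamma$ whenever $\cos\theta/\hbar>u_0$. Theorem~\ref{borel} is proved. \qed

\section{Proof of Theorem \ref{main}}\label{mainproof}

In this section $u$ is physical and $\Im t<0$. We push $\Cc$ along all broken lines, and show that only thimbles are left behind.

\subsection{Sweeping out the contour}\label{sweep}

For a monomial $f$ and a point $E$ at a regular level, put
\[ \nu_f(E)=\sum_\ell\pm\,c_0(\ell)\,c(\ell). \]
The sum is over broken lines from $\Cc$ to $(E,f)$, and the sign is that of $d\Im\Phi$ along $\Cc$ at the start.

Let $H=h(\Phi_f(E))$. Along a broken line the height increases by $\cos\theta$ times the gain. So Lemma~\ref{initial} gives $H\ge-C_t$ and $\Lambda\le CH+C_t$. Each initial monomial has at most $C$ starting points at a given level. Lemmas~\ref{initial} and~\ref{count} now give the following.
\begin{enumerate}
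\item[(1)] The sum defining $\nu_f(E)$ is finite, and the absolute values of its terms add up to at most $C_te^{CH}$.
\item[(2)] At most $C_te^{CH}$ monomials are reached at heights up to $H$, counting all levels together. The points reached have $|E|\le C_t(1+|H|)^M$.
\item[(3)] At these points, $|\omega_f|\le C_t|u|^2e^{CH-H/\hbar}\,|dE|$.
\end{enumerate}
The constant $C$ in the exponents does not depend on $t$. We take $1/\hbar_0$ larger than a fixed multiple of it.

By (2), on a compact set $\nu_f$ involves only finitely many monomials, hence finitely many irregular levels. So $\nu_f$ is piecewise constant. It jumps only across $\Cc$ and across finitely many level curves. Regard it as an integral $2$-chain in the chamber of $f$, carrying $f$. Then
\begin{equation}\label{boundary}
\partial\sum_f\nu_f\otimes f=-\Cc_0+\mathcal W+J.
\end{equation}
Here $\Cc_0$ is the contour $\Cc$ carrying the series of Lemma~\ref{initial}. The term $J$ is supported on level curves. The term $\mathcal W$ is supported on walls. By the definition of broken lines, it is a sum of arcs each carrying an integer multiple of some $f-\sum c_kf_k$.

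\subsection{Only thimbles remain}

We claim that
\begin{equation}\label{J}
J=\sum_\gamma n_\gamma\Theta_\gamma.
\end{equation}
Consider sums $\sum_fA_f\otimes f$, where $A_f$ is an integral $1$-chain in the closed chamber of $f$, and where only finitely many $f$ have support below any given height. For a point $P$ and a height $r$, form the finite sum
\[ B=\sum_{h(\Phi_f(P))\le r}(\partial A_f)(P)\,f. \]
Call the chain a \define{cycle} if the following holds for all $P$ and $r$. If $P$ is singular, then $B=0$. Otherwise $B=O(e^{-(r+\epsilon)/\hbar})$ near $P$, for some $\epsilon>0$.

The left side of \eqref{boundary} is a cycle. So is $\Cc_0$, because on both sides of a wall it expands the same function. So are the thimbles, by \eqref{cross}. So is $\mathcal W$: by \eqref{wrong}, arcs that end at a singular point carry only finite identities, whose terms have equal heights at that point. Hence $J$ is a cycle.

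For each saddle, let $n_\gamma$ be the coefficient of $J$ on the first of the two outgoing curves. By (2), only finitely many of these are nonzero below any height. Put $J'=J-\sum n_\gamma\Theta_\gamma$. Different saddles have different levels. So $J'$ is a cycle, supported on level curves, that vanishes on the first outgoing curve of every saddle.

Suppose $J'\ne0$. Let $r$ be the least height on its support, attained at $P$. Every monomial that has height $r$ at $P$ and support there must leave $P$ along a curve on which $\Re\Phi$ increases. Call such a monomial outgoing. It has only one such curve available: at a saddle the other has coefficient zero, and at a critical value this follows from \eqref{velocity}. So $B$ is a nontrivial combination of outgoing monomials.

We show that this contradicts the cycle condition. We use the fact that exponentials with distinct phases cannot cancel asymptotically at a generic $E$.

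\emph{Suppose $P$ is not singular.} Two outgoing monomials with the same phase leave along the same curve. That curve is not a wall, so they belong to the same chamber, and they coincide by Lemma~\ref{phases}(b). Near $P$, each outgoing monomial is asymptotic to a nonzero multiple of $e^{-u\Phi}$. So $B$ is not $O(e^{-(r+\epsilon)/\hbar})$ at generic points close to $P$.

\emph{Suppose $P=V(q_i)$.} Group the monomials by the holomorphic part of their phase. A group has three members, one for each vertex of the triangle, and they satisfy one three-term relation \eqref{plucker}. Any two of them are therefore independent. Only two branches of the phase exist, so at most two members are outgoing. Written in a single chamber, $B$ is a nontrivial combination of distinct monomials. So $B\ne0$.

\emph{Suppose $P$ is a critical value.} By \eqref{velocity}, an outgoing monomial contains a nonpositive power of the collapsing Wronskian of its own side. Those with power zero belong to both sides and have distinct phases. Expand the remaining left monomials at a generic point on the right. By \eqref{plucker}, only positive powers of $W_e$ appear. They cannot cancel the other outgoing monomials, whose phases are different. So $B=0$ forces the coefficients of those others to vanish. By symmetry, all coefficients vanish.

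In each case we have a contradiction. So $J'=0$, which proves \eqref{J}.

Just above the level of $\gamma$, the two incoming curves are continued by the two outgoing curves in one order. Just below, they are continued in the other order. So the jump of $\nu_f$ across an outgoing curve is the difference of its values on the two incoming curves. This is formula \eqref{ngamma}, and the sum is finite by (1).

\subsection{Convergence}

By \eqref{J} and (2), the part of $J$ below height $H$ lies on at most $C_te^{CH}$ levels, and it involves at most $C_te^{CH}$ monomials. By (1), its coefficients are at most $C_te^{CH}$. The lengths of its curves, and of the relevant parts of the walls, are bounded by a polynomial in $H$.

Sum over unit intervals of $H$ and use (3). For $\hbar<\hbar_0$, the integrals of $\omega$ over $\Cc_0$, $\mathcal W$ and $J$ all converge absolutely. The integral over $\mathcal W$ is zero, by \eqref{cross}.

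Apply Stokes' theorem to each $\nu_f\,\omega_f$ on $|E|\le R$. By (1)--(3), the term on $|E|=R$ tends to zero as $R\to\infty$. Summing over $f$ and using \eqref{boundary} gives
\[ \int_{\Cc_0}\omega=\int_J\omega=\sum_\gamma n_\gamma\int_{\Theta_\gamma}\omega. \]
Different thimbles lie on different levels, so there is no cancellation between them in $J$. The last sum therefore converges absolutely.

By \eqref{resolvent} and Section~\ref{borelproof},
\[ U=\sum_\gamma n_\gamma K_\gamma=\sum_\gamma n_\gamma\,\Ss_\theta U_\gamma. \]
The height of $\gamma$ is $\Im S_\gamma$, so (2) gives the finiteness assertion. This proves Theorem~\ref{main}. \qed

\end{document}
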